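\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Tr}{(\partial_t+v\cdot\nabla_x)}
\newcommand{\B}{\mathcal B}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Darcy's law from the Boltzmann equation]{Gas Filtration and Darcy's Law from the Boltzmann Equation with Maxwell Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hard sphere Boltzmann equation in a periodic porous medium, film or pipe, with Maxwell walls of accommodation coefficient $\alpha\in(\sqrt{2/3},1]$. The data are close to an equilibrium in each pore, but their density may range over any compact subset of $(0,\infty)$. We prove global existence, uniqueness and algebraic relaxation to local equilibrium. In the diffusive scaling the solutions converge, for all positive times, to the solution of a nonlinear filtration equation. At high density its flux is given by Darcy's law, with the Stokes permeability of the medium.
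\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Boltzmann equation; Maxwell boundary conditions; Porous media; Homogenization; Darcy's law.

\tableofcontents

\section{Introduction}

A gas that seeps through a tight rock, a membrane or a capillary may have a mean free path as large as the pores. The flow in the pore space $\Omega\subset\R^3$ is then described by the Boltzmann equation
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F)\quad\text{in }(0,\infty)\times\Omega\times\R^3,\qquad F(0)=F_0 .
\end{equation}
We work with hard spheres, so that
\[
Q(F,F)=\int_{\R^3\times\mathbb S^2}|v-v_*|\,(F'F'_*-FF_*)\,dv_*d\sigma,\qquad
v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
The solid is at rest at temperature one. Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, let $n$ be the outward normal, and let $\mathcal R_xv=v-2(v\cdot n)n$. For $x\in\partial\Omega$ and $v\cdot n<0$ we impose Maxwell's condition
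\begin{equation}\label{BC}
F(t,x,v)=(1-\alpha)F(t,x,\mathcal R_xv)+\alpha\sqrt{2\pi}\,\mu(v)\int_{v_*\cdot n>0}F(t,x,v_*)\,v_*\cdot n\,dv_* .
\end{equation}

Such a wall exchanges momentum and energy with the gas, but no mass. It leaves the one-parameter family of equilibria $\rho\mu$. At distances of many pores one therefore expects $F\approx\rho\mu$, where $\rho$ solves a filtration equation in macroscopic variables $(s,z)$:
\begin{equation}\label{FE}
\theta\,\partial_s\rho=\dv_z\big(D(\rho)\nabla_z\rho\big).
\end{equation}
Here $\theta$ is the pore volume of one period, and $\rho$ is both the density and the pressure. Darcy's law is the case where $D(\rho)$ is proportional to $\rho$. The experiments of Knudsen and Klinkenberg showed that rarefied gases depart from it.

Our purpose is to derive \eqref{FE} from \eqref{BE}--\eqref{BC}, and to recover Darcy's law when the gas is dense. The nonlinearity of \eqref{FE} is only seen when $\rho$ has variations of order one. We thus need solutions of \eqref{BE} that are far from every global Maxwellian, on time intervals containing arbitrarily many collisions.

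\subsection{Notations and assumptions}\label{sec:not}

\step{The medium.} Fix $d\in\{1,2,3\}$ and write $x=(y,x_\perp)\in\R^d\times\R^{3-d}$ and $v=(v_\parallel,v_\perp)$. The open set $\Omega\ne\R^3$ is connected, of class $C^2$, $\Z^d$-periodic in $y$ and bounded in $x_\perp$. The cases $d=3,2,1$ are porous media, films and pipes. We set
\[
Y=\Omega/\Z^d,\qquad \theta=|Y|,\qquad \Omega_R(y_0)=\{x\in\Omega:|y-y_0|<R\}.
\]
For a function $q$ on $\Omega$ we put $\overline q(y)=\int\mathbf 1_\Omega\,q\,dx_\perp$; when $d=3$ this means $\mathbf 1_\Omega q$. Given $t_0$ and $y_0$, we use the cylinders and weights
\[
\mathcal C_R(t_0,y_0)=\big((t_0-R^2)_+,t_0\big)\times\Omega_R(y_0),\qquad
\omega_R(y)=\exp\Big(-\sqrt{1+|y-y_0|^2/R^2}\Big).
\]

\step{The operators.} We mostly use the unknown $u=F/\mu$ and write $\av h=\int h\mu\,dv$. Define
\begin{gather*}
\Gamma^+(g,h)=\int|v-v_*|\,\mu_*\,g'h'_*\,dv_*d\sigma,\qquad \nu_h=\int|v-v_*|\,\mu_*h_*\,dv_*d\sigma,\\
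\Gamma(g,h)=\Gamma^+(g,h)-\tfrac12(g\nu_h+h\nu_g),\qquad Lh=2\Gamma(1,h)=-\nu h+Kh,
\end{gather*}
where $\nu=\nu_1$ is radial and comparable to $1+|v|$, and $Kh=2\Gamma^+(1,h)-\nu_h$. Both $\Gamma^+$ and $\Gamma$ are symmetric. Then \eqref{BE} reads $\Tr u=\Gamma(u,u)$, and \eqref{BC} reads
\begin{equation}\label{BCu}
u(v)=(1-\alpha)u(\mathcal R_xv)+\alpha P_\Lambda u\quad(v\cdot n<0),\qquad P_\Lambda u=\sqrt{2\pi}\,\av{u\,(v\cdot n)_+}.
\end{equation}

\step{Function spaces.} We set $|h|_2^2=\av{h^2}$ and $|h|_\nu^2=\av{\nu h^2}$. A number $\vartheta\in(0,1/4)$, depending only on $\alpha$, is fixed in \eqref{choice}. We write
\[
w(v)=e^{\vartheta|v|^2},\qquad\|h\|=\operatorname*{ess\,sup}_{x,v}|h|/w,\qquad \zeta=1-2\vartheta ,
\]
so that $\mu w$ is a multiple of $\mu^\zeta$. A \emph{solution} is a distributional solution for which $\|u(t)\|$ is bounded on bounded time intervals. Such a function is absolutely continuous along almost every free flight, has traces obeying the same bound, and satisfies Green's formula \cite{CIP,Uk}. Initial and boundary conditions refer to these traces.

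Constants, including those implied by $\lesssim$, may depend on $\Omega$, $\alpha$ and on the numbers $\rho_\pm$, $\beta$ introduced below.

\subsection{Comparison with previous studies}

Equations such as \eqref{FE} have been obtained from kinetic models by formal expansions: for porous media by Charrier and Dubroca \cite{CD}, for films by Fukui and Kaneko \cite{FK}, and for channels in \cite{So,ADTY}.

Proofs are available when the molecules do not collide with each other, which makes the problem linear. We refer to Babovsky \cite{Ba} for pipes, to \cite{BBP,BGT} for thin domains, and to Bardos, Dumas and Golse \cite{BDG} for periodic scatterers. Steady channel flows of the linearized Boltzmann equation are studied in \cite{CCLS}. At the other extreme, Darcy's law has been derived from fluid equations by Tartar \cite{Ta} and, for compressible flows, by Masmoudi \cite{Ma}. To our knowledge, \eqref{FE} has not been derived rigorously from the nonlinear Boltzmann equation.

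The $L^2$--$L^\infty$ theory of \eqref{BE} in domains was created by Guo \cite{Gu} and developed in \cite{EGKM}. Briant and Guo \cite{BG} extended it to Maxwell walls in non-convex bounded domains. Their key observation is that $K$ is nearly bounded by $3\nu$ for the weight $\mu^{-\zeta}$ with $\zeta$ close to one. For $\alpha>\sqrt{2/3}$ this removes any need to understand billiard trajectories. Later work includes hypocoercivity for all accommodation coefficients \cite{BCMT}, further nonlinear results with Maxwell walls \cite{Me}, and unbounded domains such as the infinite layer and the half-space \cite{CDZ,CCD}. All these results concern perturbations of one global Maxwellian.

We use the observation of Briant and Guo pore by pore, around an equilibrium that changes in space and time. The additional difficulty is to keep the density within fixed bounds for all times, although \eqref{BE} has no maximum principle. We overcome it with a family of approximate entropies and a large-scale H\"older estimate. The latter is proved by the compactness method of Avellaneda and Lin \cite{AL}, so our constants, unlike those of \cite{BG}, are not explicit.

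\subsection{Organisation of the article}

Section \ref{sec:main} contains the statements. The local $L^2$ estimates are in Section \ref{sec:L2}, short-time existence is in Section \ref{sec:loc}, and the linear $L^\infty$ theory is in Section \ref{sec:Linf}. Section \ref{sec:full} proves global existence and the diffusive limit. Darcy's law is obtained in Section \ref{sec:darcy}.

\section{Main results}\label{sec:main}

Throughout the paper $\alpha\in(\sqrt{2/3},1]$, the numbers $0<\rho_-\le\rho_+<\infty$ are arbitrary, and $I=[\rho_-/2,2\rho_+]$. Our first result is a global Cauchy theory.

\begin{theorem}\label{th:global}
There is $\eta_0>0$ with the following property. Let $F_0\ge0$, and assume that for some Lipschitz function $\rho_0:\R^d\to[\rho_-,\rho_+]$,
\begin{equation}\label{data}
|F_0(x,v)-\rho_0(y)\mu(v)|\le\eta_0\,\mu(v)^\zeta,\qquad|\nabla\rho_0|\le\eta_0 .
\end{equation}
Then \eqref{BE}--\eqref{BC} has a unique global nonnegative solution. Moreover, there is a function $r(t,y)$ with values in $I$ such that, for every $\beta\in(0,1)$,
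\[
\mu^{-\zeta}\,|F(t,x,v)-r(t,y)\mu(v)|+|\nabla r(t,y)|\le C_\beta(1+t)^{-\beta/2}.
\]
\end{theorem}

The matrix $D$ comes from a kinetic cell problem. For $\rho>0$ and $1\le k\le d$, Proposition \ref{pr:cell} provides a unique periodic $\chi_k=\chi_k(\rho;x,v)$ satisfying \eqref{BCu} and
\begin{equation}\label{cell}
v\cdot\nabla_x\chi_k=\rho L\chi_k-v_k,\qquad\int_Y\av{\chi_k}\,dx=0 .
\end{equation}
We define $D_{jk}(\rho)=-\int_Y\av{v_j\chi_k}\,dx$ for $1\le j,k\le d$. This matrix is symmetric, positive definite and locally Lipschitz in $\rho$.

A \emph{weak solution} of \eqref{FE} takes its values in a compact subset of $(0,\infty)$, has $\nabla_z\rho\in L^2_{loc}([0,\infty)\times\R^d)$, and satisfies the equation and the initial condition in the usual weak form.

\begin{theorem}\label{th:limit}
Let $F_0^\eps\ge0$ be data satisfying \eqref{data}, with $\rho_0$ allowed to depend on $\eps$, and let $F^\eps$ be the corresponding solutions. Assume that, as $\eps\to0$,
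\[
\overline{\textstyle\int F_0^\eps\,dv}\,(z/\eps)\rightharpoonup\theta\rho_{in}(z)\quad\text{weakly-$*$ in }L^\infty(\R^d).
\]
Then \eqref{FE} has a unique weak solution $\rho$ with datum $\rho_{in}$, and:
\begin{itemize}
\item $\mu^{-\zeta}\,|F^\eps(t,x,v)-\rho(\eps^2t,\eps y)\mu(v)|\to0$ uniformly when $(\eps^2t,\eps y)$ stays in a compact subset of $(0,\infty)\times\R^d$;
\item the mass flux $\eps^{-1}\,\overline{\int v_\parallel F^\eps\,dv}\,(s/\eps^2,z/\eps)$ converges weakly in $L^2_{loc}([0,\infty)\times\R^d)$ to $-D(\rho)\nabla_z\rho$.
\end{itemize}
\end{theorem}

To state Darcy's law, let $\mathfrak m=\av{v_1v_2\,(-L)^{-1}(v_1v_2)}>0$ be the Chapman--Enskog viscosity. For $\xi\in\R^d$ let $W_\xi$ be the periodic solution of the Stokes problem
\[
-\Delta W_\xi+\nabla p=(\xi,0),\qquad\dv W_\xi=0\ \text{ in }Y,\qquad W_\xi=0\ \text{ on }\partial Y .
\]
The permeability is the $d\times d$ matrix given by $\mathsf K\xi=\int_Y(W_\xi)_\parallel\,dx$.

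\begin{theorem}\label{th:darcy}
We have $D(\rho)/\rho\to\mathsf K/\mathfrak m$ as $\rho\to\infty$. Moreover, let $\rho_-\le\rho_{in}\le\rho_+$, and let $\rho_\lambda$ solve \eqref{FE} with datum $\lambda\rho_{in}$. As $\lambda\to\infty$, the function $\lambda^{-1}\rho_\lambda(s/\lambda,z)$ converges in $L^2_{loc}$ to the weak solution of the porous medium equation
\[
\theta\,\partial_s\rho=\dv_z\Big(\rho\,\frac{\mathsf K}{\mathfrak m}\nabla_z\rho\Big),\qquad\rho(0)=\rho_{in}.
\]
\end{theorem}

\begin{remark}\label{rk}
Some comments are in order.
\begin{enumerate}
\item The ratio $\rho_+/\rho_-$ is arbitrary, and the data need no limit at infinity. Every measurable $\rho_{in}$ with values in $[\rho_-,\rho_+]$ occurs in Theorem \ref{th:limit}: take $F_0^\eps=\rho_{in}^\eps(\eps y)\mu$, where $\rho_{in}^\eps$ is a mollification at scale $\sqrt\eps$.
\item The number $\eta_0$ does not depend on $\eps$. The data may therefore carry kinetic perturbations, oscillating at the pore scale, that do not vanish in the limit. No convexity or finite horizon assumption is made.
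\item Take $F_0$ independent of $\eps$, with $\rho_0=\rho_\pm$ for $\pm y_1$ large and $\rho_-<\rho_+$. Theorem \ref{th:limit} gives convergence to a self-similar front of arbitrary strength. In particular the decay rate in Theorem \ref{th:global} cannot be faster than $t^{-1/2}$.
\item We do not treat vacuum, non-isothermal walls, or data far from equilibrium within a single pore. The dense limit is taken after the diffusive one. The lower bound on $\alpha$ enters only through Proposition \ref{pr:Linf}.
\end{enumerate}
\end{remark}

\subsection{Description of the strategy}

\step{Step 1: Approximate entropies.} We write $u=r+f$, where $r$ is the density averaged over a few pores. For convex $\Phi$, the second order Taylor polynomial of $\Phi(u)$ at $r$ is almost dissipated. Quadratic functions $\Phi$ give a Caccioppoli inequality. Exponentials give a maximum principle for $r$, up to an error equal to the local oscillation of $u$ times the logarithm of the elapsed time.

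\step{Step 2: From local $L^2$ bounds to $L^\infty$ bounds.} We prove a version of the estimate of \cite{BG} that allows a variable density and involves only $L^2$ norms on unit cylinders.

\step{Step 3: Decay of the local oscillation.} One compactness lemma shows that large-scale limits solve \eqref{FE} or its linearization at a constant. Liouville theorems for these equations force the local oscillation to decay like $t^{-\beta/2}$.

\step{Step 4: Conclusion.} The errors of Step 1 are now summable over dyadic time intervals. Hence $r$ stays in $I$ and the solution is global. The same compactness lemma gives the diffusive limit.

\section{Local $L^2$ theory}\label{sec:L2}

Fix $0\le\varphi\in C_c^\infty(\{|y|<2\})$ with $\sum_{k\in\Z^d}\varphi(\cdot+k)=1$. Then $\int\varphi=1$ and $\varphi*\overline1=\theta$. To a solution $u$ we associate
\[
r=\theta^{-1}\varphi*\overline{\av u},\qquad f=u-r,\qquad\Delta(t)=\|f(t)\|+\|\nabla r(t)\|_{L^\infty}.
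\]
No mass crosses the wall, so
\begin{equation}\label{mass}
\theta\,\partial_tr+\dv_y\big(\varphi*\overline{\av{v_\parallel f}}\big)=0 .
\end{equation}
It follows that, for every constant $\ell$,
\begin{equation}\label{rbound}
|r(t,y)-\ell|^2+|\nabla r(t,y)|^2\lesssim\int_{\Omega_2(y)}|u(t)-\ell|_2^2\,dx,\qquad|\partial_tr|\lesssim\Delta .
\end{equation}
We call $u$ \emph{admissible} on a time interval if $r$ takes its values in $I$ and $\Delta\le\delta_0$ there. The constant $\delta_0>0$ will be decreased finitely many times, independently of $\beta$. The goal of this section is the following statement.

\begin{prop}\label{pr:L2}
There is $R_*\ge1$ such that, for $\delta_0$ small, every solution admissible on $[t_1,t_2]$ has the following properties.
\begin{enumerate}
\item[(i)] If $t_2\ge t_1+1$, $R\ge R_*$ and $\ell\in\R$, then
\[
\int_{t_1}^{t_2}\!\!\int_{\R^d}\omega_R\big(\overline{|f|_\nu^2}+|\nabla r|^2\big)
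\lesssim\int_\Omega\omega_R|u(t_1)-\ell|_2^2+\frac1{R^2}\int_{t_1}^{t_2}\!\!\int_\Omega\omega_R|u-\ell|_2^2 .
\]
\item[(ii)] If $\Delta\le\delta$ on $[t_1,t_2]$, then
\[
\inf r(t_1)-C\delta\log(2+t_2-t_1)\le r(t_2,y)\le\sup r(t_1)+C\delta\log(2+t_2-t_1).
\]
\end{enumerate}
\end{prop}

\subsection{Preliminary properties of the collision and boundary operators}

The operator $L$ is self-adjoint in $L^2(\mu\,dv)$, commutes with orthogonal changes of velocity, and has kernel spanned by $1,v,|v|^2$. Let $\pi_L$ be the projection on this kernel and $h^\perp=h-\pi_Lh$. Then
\begin{equation}\label{gap}
-\av{hLh}\gtrsim|h^\perp|_\nu^2,\qquad|\nu^{-1}\Gamma(g,h)|_\nu\lesssim|g|_\nu|h|_\nu,\qquad|\nu^{-1}Lh|_\nu\lesssim|h^\perp|_\nu .
\end{equation}
The first bound is classical \cite{CIP,Mo}. The second follows by duality from the Cauchy--Schwarz inequality for the measure $|v-v_*|\mu\mu_*\,dv\,dv_*d\sigma$, since $|v-v_*|\lesssim\nu\nu_*$. It implies the third.

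Let $g$ and $h$ satisfy \eqref{BCu}, and set $\check g(v)=g(-v)$. The change of variables $v\mapsto\mathcal R_xv$ on the incoming velocities gives, at the wall,
\begin{equation}\label{wall}
\begin{gathered}
\av{h\,v\cdot n}=0,\qquad\av{\check g\,h\,v\cdot n}=0,\\
\tfrac12\av{h^2\,v\cdot n}=\B(h):=\tfrac{\alpha(2-\alpha)}2\,\av{(h-P_\Lambda h)^2(v\cdot n)_+}.
\end{gathered}
\end{equation}

Finally, let $\Sigma$ be a small open piece of $\partial\Omega$, and $V$ a ball of velocities such that $v\cdot n\ge c_0>0$ on $\Sigma\times V$. Let $\mathcal N$ be the intersection of $\Omega$ with a neighbourhood of the closure of $\Sigma$. Averaging along short backward flights gives the trace estimate
\begin{equation}\label{trace}
\int_{1/2}^1\int_{\Sigma\times V}h^2\lesssim\int_0^1\int_{\mathcal N\times V}\big(h^2+|\Tr h|^2\big).
\end{equation}

\subsection{Local control of the fluid part}

The next lemma is a local counterpart of the macroscopic estimates of \cite{Gu,EGKM,BG}. Poincar\'e inequalities in space-time were used in a similar way for kinetic Fokker--Planck equations in \cite{AAMN}.

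\begin{lemma}\label{le:poinc}
There is $R_1$ such that the following holds. Let $\Tr h=g$ on $(0,1)\times\Omega\times\R^3$, with $h/w$ and $g/(\nu w)$ bounded for bounded $x$. Then, for every $y_0$,
\[
\inf_{\ell\in\R}\int_0^1\!\!\int_{\Omega_3(y_0)}|h-\ell|_\nu^2\lesssim\int_0^1\!\!\int_{\Omega_{R_1}(y_0)}\big(|h^\perp|_\nu^2+|\nu^{-1}g|_\nu^2\big)+\int_0^1\!\!\int_{\partial\Omega\cap\{|y-y_0|<R_1\}}\B(h).
\]
\end{lemma}

\begin{proof}
By periodicity we may assume $|y_0|\le1$. Cover $\Omega_5(0)$ by finitely many balls contained in $\Omega$ and Lipschitz boundary patches of $\Omega$. Join these sets by chains of balls in $\Omega$. The union $\mathcal O$ is connected and lies in $\Omega_{R_1}(y_0)$ for a fixed $R_1$. Let $E^2$ be the right-hand side of the inequality.

\step{Step 1: Reduction to finite dimension.} Write $\pi_Lh=a+b\cdot v+c|v|^2$. In the identity
\[
\Tr\pi_Lh=g-\Tr h^\perp
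\]
the left-hand side is a cubic polynomial in $v$. Taking moments, we find that
\[
\mathcal A(a,b,c):=\big(\partial_ta,\ \partial_tb+\nabla a,\ \partial_tc\,\mathrm{Id}+\nabla^sb,\ \nabla c\big)
\]
is $O(E)$ in $H^{-1}((0,1)\times\mathcal O)$, where $\nabla^sb$ is the symmetric gradient. We have
\[
\partial_j\partial_kb_i=\partial_j(\nabla^sb)_{ik}+\partial_k(\nabla^sb)_{ij}-\partial_i(\nabla^sb)_{jk},\qquad
\partial_t^2b=\partial_t(\partial_tb+\nabla a)-\nabla\partial_ta .
\]
So $\nabla^2b$ and $\partial_t^2b$ are combinations of first derivatives of the components of $\mathcal A$. Hence every third order derivative in $(t,x)$ of $b$, and then of $a$ and $c$, is a combination of their second derivatives.

On a bounded connected Lipschitz domain, Ne\v cas' inequalities
\[
\|\phi\|_{H^{-k}}\lesssim\|\phi\|_{H^{-k-1}}+\|\nabla\phi\|_{H^{-k-1}}\qquad(k\ge0)
\]
hold \cite{Ne,AG}. With the compactness of $L^2\subset H^{-3}$ they give $\inf_{\deg q\le2}\|\phi-q\|_{L^2}\lesssim\|\nabla^3\phi\|_{H^{-3}}$. This extends to connected finite unions of such domains, by comparing the polynomials on the overlaps.

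Therefore $(a,b,c)$ is within $O(E)$ in $L^2$ of a triple $q$ of polynomials of degree at most two. Since $\mathcal Aq=O(E)$ in $H^{-1}$ and the dimension is finite, we may assume $\mathcal Aq=0$. Write $q=(a_q,b_q,c_q)$ and $p=a_q+b_q\cdot v+c_q|v|^2$. Then
\[
\Tr p=0,\qquad\int_0^1\!\!\int_{\mathcal O}|h-p|_\nu^2\lesssim E^2 .
\]

\step{Step 2: The effect of the wall.} Apply \eqref{trace} to $h-p$, with $\Sigma\subset\{|y|<2\}$. As $P_\Lambda h$ does not depend on $v$, we obtain
\begin{equation}\label{form}
\int_{1/2}^1\int_\Sigma\int_{V\times V}|p(t,x,v)-p(t,x,\tilde v)|^2\lesssim E^2 .
\end{equation}
Suppose that the left-hand side vanishes. Then $b_q=0$ and $c_q=0$ on $(1/2,1)\times\Sigma$. The polynomial $c_q$ depends only on $t$, so it is zero. Hence $b_q(t,\cdot)$ is an infinitesimal rigid motion. It vanishes on a surface, so it is zero too, and $a_q$ is constant.

The quadratic form in \eqref{form} is thus definite on our finite-dimensional space modulo constants. It follows that $p$ is within $O(E)$ of a constant.
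\end{proof}

\subsection{Approximate entropies}

For a smooth function $\Phi$ with $\Phi''>0$ we define
\[
H(t)=\int_\Omega\omega_R\Big[\Phi(r)+\Phi'(r)\av f+\tfrac12\Phi''(r)|f|_2^2\Big]dx .
\]

\begin{lemma}\label{le:entropy}
There is $\delta_1>0$ such that the following holds for $\delta_0\le\delta_1$ and $R\ge1/\delta_1$. Let $u$ be admissible on $[t_1,t_2]$, with $t_2\ge t_1+1$. Assume that $|\Phi'''|\sup_{[t_1,t_2]}\Delta\le\delta_1\Phi''$ on $I$. Then
\[
H(t_2)+\frac1C\int_{t_1}^{t_2}\!\!\int_{\R^d}\omega_R\Phi''(r)\big(\overline{|f|_\nu^2}+|\nabla r|^2\big)\le H(t_1)+\frac C{R^2}\int_{t_1}^{t_2}\!\!\int_\Omega\omega_R\frac{\Phi'(r)^2}{\Phi''(r)},
\]
where $C$ does not depend on $\Phi$ or $R$.
\end{lemma}

\begin{proof}
Set $m=\omega_R\Phi''(r)$. By \eqref{rbound}, $|\partial_tm|+|\nabla m|\lesssim\delta_1m$. The function $f$ satisfies \eqref{BCu} and
\[
\Tr f=rLf+\Gamma(f,f)-\Tr r .
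\]
Multiply by $mf\mu$, integrate, and use \eqref{gap}, \eqref{wall} and $|v|\lesssim\nu$. With $\mathcal D=\int_\Omega m|f^\perp|_\nu^2+\int_{\partial\Omega}m\B(f)$, this gives
\[
\frac12\frac d{dt}\int_\Omega m|f|_2^2+\frac{\mathcal D}C\le C\delta_1\int_\Omega m|f|_\nu^2-\int_\Omega m\big(\partial_tr\,\av f+\nabla r\cdot\av{v_\parallel f}\big).
\]
On the other hand, $\av f=\av u-r$, and $\partial_t\av u+\dv_x\av{vf}=0$ with no flux at the wall. Hence
\[
\frac d{dt}\int_\Omega\omega_R\big[\Phi(r)+\Phi'(r)\av f\big]=\int_\Omega m\big(\partial_tr\,\av f+\nabla r\cdot\av{v_\parallel f}\big)+\int_\Omega\Phi'(r)\nabla\omega_R\cdot\av{v_\parallel f}.
\]
In the sum the derivatives of $r$ cancel:
\begin{equation}\label{Hprime}
H'+\frac{\mathcal D}C\le C\delta_1\int_\Omega m|f|_\nu^2+\frac CR\int_\Omega\omega_R|\Phi'(r)|\,|f|_2 .
\end{equation}

Now apply Lemma \ref{le:poinc} to $u$ on a unit time interval, around an arbitrary point $y_1$. We have $u^\perp=f^\perp$, $\B(u)=\B(f)$ and
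\[
|\nu^{-1}\Gamma(u,u)|_\nu\lesssim|f^\perp|_\nu+\delta_1|f|_\nu .
\]
By \eqref{rbound}, the left-hand side of that lemma controls the integral of $\overline{|f|_\nu^2}+|\nabla r|^2$ over $\{|y-y_1|<1\}$. The weight $m$ varies by a bounded factor on the sets involved. We multiply by its value at $y_1$ at the start of the interval, integrate in $y_1$, and cover $[t_1,t_2]$ by unit subintervals with overlap at most two. For small $\delta_1$ we get
\[
\int_{t_1}^{t_2}\!\!\int_{\R^d}m\big(\overline{|f|_\nu^2}+|\nabla r|^2\big)\lesssim\int_{t_1}^{t_2}\mathcal D .
\]
Insert this in \eqref{Hprime}, decrease $\delta_1$, and apply Young's inequality to the last term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:L2}]
Let $R_*=1/\delta_1$. For $\Phi(r)=(r-\ell)^2/2$ we have $H=\frac12\int_\Omega\omega_R|u-\ell|_2^2$. Thus (i) follows from Lemma \ref{le:entropy} and \eqref{rbound}.

For (ii) take $\Phi(r)=e^{\lambda r}$ with $\lambda=\pm\delta_1/\delta$, and $R=R_*+\sqrt{t_2-t_1}$. The bracket defining $H$ equals $e^{\lambda r}(1+O(\delta_1))$. So $H$ is comparable to $\int_\Omega\omega_Re^{\lambda r}$, provided $\delta_1$ was chosen small.

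For $t\le t_1+1$ we have $H(t)\lesssim H(t_1)$, because $|\lambda\partial_tr|\lesssim1$. For later times Lemma \ref{le:entropy} applies. In both cases
\[
H(t)\lesssim H(t_1)+R^{-2}\int_{t_1}^tH,
\]
and Gronwall's lemma gives $H(t_2)\lesssim H(t_1)$. Since $|\lambda\nabla r|\lesssim1$ and $|\Omega_1(y_0)|\ge\theta$,
\[
e^{\lambda r(t_2,y_0)}\lesssim H(t_2)\lesssim R^d\sup_ye^{\lambda r(t_1,y)}.
\]
Taking logarithms, for both signs of $\lambda$, proves (ii).
\end{proof}

\section{Transport with the collision frequency and short-time existence}\label{sec:loc}

Here we construct solutions on a time interval of fixed length.

\begin{prop}\label{pr:loc}
There are $\eta_1,T_*,C_*>0$ with the following property. Let $\eta\le\eta_1$, let $\rho_0:\R^d\to I$ satisfy $|\nabla\rho_0|\le\eta$, and let $u_0\ge0$ satisfy $\|u_0-\rho_0\|\le\eta$. Then there is exactly one nonnegative solution on $[0,T_*]$ with datum $u_0$, and
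\[
\|r(t)-\rho_0\|_{L^\infty}+\Delta(t)\le C_*\eta\qquad(0\le t\le T_*).
\]
\end{prop}

\subsection{The damped transport equation}

\begin{lemma}\label{le:transport}
Let $\vartheta\in(0,1/4)$ be arbitrary, and let $\varsigma(t,x,v)$ be comparable to $\nu(v)$. The equation $\Tr h+\varsigma h=\nu g_1+g_2$, with \eqref{BCu} and a given initial datum, has a unique solution. It is nonnegative when the data are, and
\[
\|h(t)\|\lesssim\|h(0)\|+\sup_{[0,t]}\|g_1\|+t\sup_{[0,t]}\|g_2\| .
\]
\end{lemma}

\begin{proof}
We correct the weight by a term in $n\cdot v$, a device also used in \cite{CM}. Extend $n$ to a periodic $C^1$ field and set
\[
\Theta=w+C_2-C_1\,\frac{n\cdot v}{\nu}.
\]
At the wall, for $v\cdot n<0$,
\[
\Theta(v)-(1-\alpha)\Theta(\mathcal R_xv)-\alpha P_\Lambda\Theta\ge\alpha\big(C_1P_\Lambda(n\cdot v/\nu)-P_\Lambda w\big),
\]
which is nonnegative for $C_1$ large. Since $|v\cdot\nabla_x\Theta|\lesssim C_1\nu$, we can then choose $C_2$ so that $w\le\Theta\lesssim w$ and $v\cdot\nabla_x\Theta+\varsigma\Theta\gtrsim\nu w$.

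For nonnegative data, solve a sequence of inflow problems along characteristics. The first has zero inflow, and each subsequent inflow is computed by \eqref{BCu} from the previous outflow. The iterates increase and stay below
\[
C\big(\|h(0)\|+\sup\|g_1\|+t\sup\|g_2\|\big)\Theta .
\]
Their limit is a solution. Signed data are handled by linearity. Uniqueness follows from the $L^2$ estimate with weight $\omega_R\mu$ and $R$ large, since $\B\ge0$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:loc}}

Conservation of energy gives $w'w'_*=ww_*$. Hence $\Gamma^+(w,w)=w\nu_w\lesssim\nu w$. We also have, for $0\le\vartheta_1<\vartheta_2<1/4$ and $w_i=e^{\vartheta_i|v|^2}$,
\begin{equation}\label{gain}
\Gamma^+(w_1,w_2)+w_1\nu_{w_2}\lesssim w_2 .
\end{equation}
Indeed, $w_1'w_{2*}'=w_2w_{2*}e^{-(\vartheta_2-\vartheta_1)|v'|^2}$. When $\sigma$ is uniform on the sphere, the first coordinate of $v'$ is uniform on an interval of length $|v-v_*|$. So the integral of the exponential in $\sigma$ is $O(|v-v_*|^{-1})$.

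Write $u=\rho_0+h$ and $\tilde h=|u|-\rho_0$. The equation $\Tr u+\nu_uu=\Gamma^+(|u|,|u|)$ is equivalent to
\[
\Tr h+\rho_0\nu h=\big[\Gamma^+(\tilde h,\tilde h)-h\nu_h-v_\parallel\cdot\nabla\rho_0\big]+\rho_0\big[2\Gamma^+(1,\tilde h)-\nu_h\big].
\]
Apply Lemma \ref{le:transport} with the first term as $\nu g_1$ and the second as $g_2$. The map $h\mapsto\tilde h$ is $1$-Lipschitz and vanishes at $0$. For small $\eta_1$ and $T_*$ we therefore get a contraction on a ball $\sup_{[0,T_*]}\|h\|\le C\eta$.

For the fixed point, $\nu_u$ is comparable to $\nu$. Lemma \ref{le:transport} then gives $u\ge0$, so $u$ solves the Boltzmann equation. The bounds on $r$ and $\Delta$ follow from \eqref{rbound} with $\ell=\rho_0(y)$.

Let $\tilde u$ be another nonnegative solution. Put $U=u+\tilde u$ and $h=\tilde u-u$. Then
\[
\Tr h+\tfrac12\nu_Uh=\Gamma^+(U,h)-\tfrac12U\nu_h ,
\]
and $\nu_U\ge\nu_u$ is comparable to $\nu$. By \eqref{gain}, the right-hand side is a bounded operator of $h$ in the supremum norm with any exponent $\vartheta_2\in(\vartheta,1/4)$. Lemma \ref{le:transport} with this exponent gives $h=0$ on successive short intervals. \qed

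\section{$L^\infty$ theory for the linear operator with a variable density}\label{sec:Linf}

The following estimate is where the idea of Briant and Guo \cite[Section 5]{BG} is used. Since we need a variable coefficient, an unbounded domain and local norms, we prove it in full.

\begin{prop}\label{pr:Linf}
Let $\varrho(t,x)$ be measurable with values in $I$. Let $h$ be a solution on $[0,T]$ of $\Tr h=\varrho Lh+\nu g$ with \eqref{BCu}. Then, with a constant independent of $T$,
\[
\sup_{[0,T]}\|h\|\lesssim Z:=\|h(0)\|+\sup_{[0,T]}\|g\|+\sup_{t\le T,\ y}\Big(\int_{\mathcal C_1(t,y)}|h|_2^2\Big)^{1/2}.
\]
\end{prop}

\subsection{Pointwise estimates on $K$}

We have $|Kh|\le K^\sharp|h|$, where $K^\sharp h=2\Gamma^+(1,h)+\nu_h$. As $w\ge1$ and $w'\le ww_*$,
\begin{equation}\label{three}
K^\sharp w\le3w\nu_w\le3\kappa\,\nu w,\qquad\kappa:=\sup_v\nu_w/\nu .
\end{equation}
Both $\kappa$ and the constant $P_\Lambda w$ tend to $1$ as $\vartheta\to0$. Since $3(1-\alpha^2)<1$, we can fix $\vartheta\in(0,1/4)$ such that
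\begin{equation}\label{choice}
3\kappa\,(1-\alpha)(1+\alpha P_\Lambda w)<1 .
\end{equation}

The operator $K^\sharp$ has the classical kernel \cite{CIP}
\[
k(v,\tilde v)=4\pi|v-\tilde v|\,\mu(\tilde v)+\frac8{\sqrt{2\pi}\,|v-\tilde v|}\exp\Big(-\frac{(\tilde v\cdot(v-\tilde v))^2}{2|v-\tilde v|^2}\Big).
\]
By \eqref{gain}, $K^\sharp w=o(\nu w)$ as $|v|\to\infty$. For bounded $v$, the functions $k(v,\cdot)w$ are uniformly integrable and have uniform Gaussian tails. So for every $\gamma>0$ we can split $k=k_1+k_2$ into nonnegative parts with
\begin{equation}\label{split}
k_1\le C_\gamma\mathbf 1_{\{|v|,|\tilde v|\le C_\gamma\}},\qquad\int k_2(v,\tilde v)w(\tilde v)\,d\tilde v\le\gamma\,\nu w .
\end{equation}

\subsection{Proof of Proposition \ref{pr:Linf}}

With essential suprema over $[0,T]$ and the remaining variables, set
\[
S=\sup|h|/w,\qquad S_\Lambda=\sup|P_\Lambda h|,\qquad S_K=\sup K^\sharp|h|/(\nu w).
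\]
We call a quantity \emph{negligible} if, for every $\gamma>0$, it is at most $\gamma S+C_\gamma Z$ uniformly in its variables.

\step{Step 1: One free flight.} Let $t_b(x,v)\in(0,\infty]$ be the backward exit time and $x_b=x-t_bv$. Let
\[
E(\tau)=\exp\Big(-\nu\int_0^\tau\varrho(t-\tau',x-\tau'v)\,d\tau'\Big),
\]
which decays exponentially in $\tau$. Duhamel's formula and \eqref{BCu} give, almost everywhere in the interior and on the outgoing boundary,
\begin{equation}\label{duhamel}
|h(t,x,v)|\le CZw+\mathbf 1_{t_b<t}E(t_b)(1-\alpha)Sw+\alpha\,\mathcal I_\Lambda+\mathcal I_K,
\end{equation}
where
\[
\mathcal I_\Lambda=\mathbf 1_{t_b<t}E(t_b)\,|P_\Lambda h|(t-t_b,x_b),\qquad
\mathcal I_K=\int_0^{t\wedge t_b}E(\tau)\,\big(\varrho K^\sharp|h|\big)(t-\tau,x-\tau v,v)\,d\tau .
\]
Since $\mathcal I_K\le(1-E(t\wedge t_b))S_Kw$, we deduce
\begin{equation}\label{max}
S\le\max\{(1-\alpha)S+\alpha S_\Lambda,\ S_K\}+CZ .
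\end{equation}

\step{Step 2: For each $N$, $\int_{|v|\le N}\mathcal I_K\,dv$ is negligible.} The times $\tau\notin(\gamma,1/\gamma)$ and the kernel $k_2$ contribute $o(1)S$ as $\gamma\to0$. What remains is at most
\[
C_\gamma\int_\gamma^{1/\gamma}\int_{|v|\le N}\int_{|\tilde v|\le C_\gamma}\mathbf 1_{\tau<t\wedge t_b}\,|h|(t-\tau,x-\tau v,\tilde v)\,d\tilde v\,dv\,d\tau .
\]
The map $v\mapsto x-\tau v$ has Jacobian at least $\gamma^3$. The integral is therefore controlled by the $L^2$ norms of $h$ on a bounded number of unit cylinders, and hence by $C_{\gamma,N}Z$.

\step{Step 3: For $x\in\partial\Omega$ and each $N$, $\int_{|v|\le N,\ v\cdot n>0}\mathcal I_\Lambda\,dv$ is negligible.} The velocities with $v\cdot n<\gamma$ or $t_b>1/\gamma$ contribute $o(1)S$. For the others, $t_b\ge c_{\gamma,N}>0$, by the uniform interior ball condition.

The map $(\tau,x')\mapsto(x-x')/\tau$, defined on $(0,\infty)\times\partial\Omega$, has Jacobian $|n(x')\cdot(x-x')|\tau^{-4}$. By the area formula, the remaining part is at most $C_{\gamma,N}\int|P_\Lambda h|$, where the integral is over a subset of $(0,T)\times\partial\Omega$ of diameter at most $C_{\gamma,N}$.

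This last integral is itself negligible. Indeed, in the definition of $P_\Lambda h$ we may discard large and almost tangent velocities, at the cost of an arbitrarily small multiple of $S$. For the other velocities and small $\tau_0$,
\[
|h(t',x',v)|\le\frac1{\tau_0}\int_0^{\tau_0}|h(t'-\tau,x'-\tau v,v)|\,d\tau+C\tau_0(S+Z)\qquad(t'>\tau_0),
\]
because $|\Tr h|\lesssim\nu w(S+Z)$. The map $(\tau,x')\mapsto x'-\tau v$ is injective there, with Jacobian $v\cdot n(x')$. The first term thus contributes $C_{\tau_0}Z$. The second term and the times $t'<\tau_0$ contribute $C\tau_0(S+Z)$, and $\tau_0$ is arbitrarily small.

\step{Step 4: Conclusion.} Apply $P_\Lambda$ to \eqref{duhamel}, after discarding large velocities. Steps 2 and 3 give
\[
S_\Lambda\le(1-\alpha)(P_\Lambda w)\,S+\text{negligible}.
\]
Next integrate \eqref{duhamel} against $k_1$, bounding $\mathcal I_\Lambda$ by $S_\Lambda w$. From \eqref{three}, \eqref{split} and Step 2,
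\[
S_K\le3\kappa\big[(1-\alpha)S+\alpha S_\Lambda\big]+\text{negligible}.
\]
With \eqref{max} we obtain $S\le3\kappa(1-\alpha)(1+\alpha P_\Lambda w)S+\text{negligible}$. By \eqref{choice}, $S\lesssim Z$. \qed

\subsection{The cell problem}

\begin{prop}\label{pr:cell}
For $\rho>0$, problem \eqref{cell} with \eqref{BCu} has a unique periodic solution with $\|\chi_k\|<\infty$. This norm is locally bounded in $\rho$. The matrix $D(\rho)$ is symmetric, positive definite and locally Lipschitz in $\rho$.
\end{prop}

\begin{proof}
As $\rho_\pm$ are arbitrary, we may assume $\rho\in I$. Let $h$ solve $\Tr h=\rho Lh$ with \eqref{BCu} and $h(0)=v_k$. It exists globally by Lemma \ref{le:transport} and \eqref{gain}, is periodic by uniqueness, and has zero mass on $Y$.

Let $\mathcal E(t)=\int_Y|h(t)|_2^2$. The energy identity shows that $\mathcal E$ is nonincreasing. Combined with Lemma \ref{le:poinc}, it gives
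\[
\mathcal E(t+1)\le\int_t^{t+1}\mathcal E\lesssim\mathcal E(t)-\mathcal E(t+1).
\]
So $\mathcal E$ decays exponentially. Proposition \ref{pr:Linf}, applied to $e^{\delta t}h$ with $\delta$ small, gives $\|h(t)\|\lesssim e^{-\delta t}$. Then $\chi_k=-\int_0^\infty h\,dt$ solves \eqref{cell}. The difference of two solutions has no dissipation, and vanishes by Lemma \ref{le:poinc}.

For $\rho'\in I$, the function $\psi=\check\chi_j(\rho')$ satisfies
\begin{equation}\label{adj}
-v\cdot\nabla_x\psi=\rho'L\psi+v_j,\qquad\int_Y\av{v_k\psi}=D_{kj}(\rho').
\end{equation}
By \eqref{wall}, Green's formula for $\chi_k(\rho)\psi$ has no boundary term. It reads
\[
D_{kj}(\rho')-D_{jk}(\rho)=(\rho-\rho')\int_Y\av{\psi\,L\chi_k(\rho)} .
\]
This proves symmetry and the Lipschitz bound.

Finally let $\xi\in\R^d$ and $\chi=\sum\xi_k\chi_k$. Then
\[
\xi\cdot D(\rho)\xi=-\rho\int_Y\av{\chi L\chi}+\int_{\partial Y}\B(\chi)\ge0 .
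\]
If this vanishes, then $v\cdot\nabla_x(\chi+\xi\cdot y)=0$, and Lemma \ref{le:poinc} shows that $\chi+\xi\cdot y$ is constant on $\Omega_3(0)$. Periodicity of $\chi$ forces $\xi=0$.
\end{proof}

\section{Global Cauchy theory and diffusive limit for the nonlinear equation}\label{sec:full}

We now prove Theorems \ref{th:global} and \ref{th:limit}. Both rest on the compactness lemma below.

\subsection{Compactness at large scales}

Let $\eps_n\to0$ and $\ell_n\in I$, and let $A_n>0$ be bounded. Let $u_n=r_n+f_n$ be admissible solutions. In the variables $s=\eps_n^2(t-t_n)$ and $z=\eps_ny$, for some times $t_n$, we consider
\[
U_n=\frac{r_n-\ell_n}{A_n},\qquad g_n=\frac{f_n}{\eps_nA_n},\qquad J_n=\overline{\av{v_\parallel g_n}} .
\]

\begin{lemma}\label{le:compact}
Let $\mathcal S$ be $(0,\infty)$ or $(-\infty,0)$. Assume that on each bounded subset of $\mathcal S\times\R^d$ these functions are defined for large $n$, and that $U_n^2+|\nabla_zU_n|^2+\overline{|g_n|_\nu^2}$ is bounded in $L^1$ there. Then, along a subsequence, $A_n\to A$, $\ell_n\to\ell$, and on bounded subsets
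\[
U_n\to U\ \text{ strongly in }L^2,\qquad J_n\rightharpoonup-D(\ell+AU)\nabla_zU\ \text{ weakly in }L^2 .
\]
Moreover $\theta\,\partial_sU=\dv_z\big(D(\ell+AU)\nabla_zU\big)$.
\end{lemma}

\begin{proof}
Equation \eqref{mass} becomes
\begin{equation}\label{massn}
\theta\,\partial_sU_n+\dv_z(\varphi_n*J_n)=0,\qquad\varphi_n=\eps_n^{-d}\varphi(\cdot/\eps_n).
\end{equation}
By the Aubin--Lions lemma we may assume that $U_n\to U$ strongly. Hence $r_n\to\rho:=\ell+AU$ strongly. We may also assume $J_n\rightharpoonup J$ and $\overline{|g_n|_\nu}\rightharpoonup G$ weakly in $L^2$ on bounded sets. Then $\theta\partial_sU+\dv J=0$, and it remains to identify $J$.

We use Tartar's oscillating test functions \cite{Ta}. Fix $\rho'\in I$, let $\psi$ be as in \eqref{adj}, and let $\phi(s,z)$ be smooth with compact support. The function $u_n-\ell_n=A_n(U_n+\eps_ng_n)$ satisfies \eqref{BCu} and
\[
\Tr(u_n-\ell_n)=r_nLf_n+\Gamma(f_n,f_n).
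\]
Test this against $\phi\,\psi\,\mu$ and divide by $\eps_nA_n$. There is no boundary term, by \eqref{wall}. The only singular term is $\eps_n^{-1}\phi\,U_n\av{v\cdot\nabla_x\psi}$, and it vanishes because $\av{\rho'L\psi+v_j}=0$. The quadratic term is $O(\eps_n)$ by \eqref{gap}. We are left with
\[
\iint\phi\,(J_n)_j=\iint U_n\nabla_z\phi\cdot\overline{\av{v_\parallel\psi}}+\iint\phi\,(r_n-\rho')\,\overline{\av{g_nL\psi}}+O(\eps_n),
\]
all integrals being in $ds\,dz$.

The bounded periodic function $\overline{\av{v_k\psi}}(z/\eps_n)$ converges weakly to its mean $D_{kj}(\rho')$. Also $|\av{g_nL\psi}|\lesssim|g_n|_\nu$, uniformly for $\rho'\in I$. Passing to the limit, we get
\[
|J+D(\rho')\nabla_zU|\lesssim|\rho-\rho'|\,G\quad\text{almost everywhere}.
\]
Outside one null set this holds for all rational $\rho'\in I$. Letting $\rho'\to\rho(s,z)$ gives $J=-D(\rho)\nabla_zU$.
\end{proof}

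\subsection{Decay of the local oscillation}

For a solution admissible on $[0,t_0]$, a point $y_0\in\Z^d$ and $R\ge1$, set
\[
e(R,\ell)=\Big(R^{-d-2}\int_{\mathcal C_R(t_0,y_0)}|u-\ell|_2^2\Big)^{1/2},\qquad e(R)=\min_{\ell\in I}e(R,\ell).
\]
These quantities are bounded by a constant when $\ell\in I$.

\begin{prop}\label{pr:holder}
For $\delta_0$ small and every $\beta\in(0,1)$, there is $\ell\in I$ such that
\begin{equation}\label{holder}
e(R,\ell)\lesssim(R/\sqrt{t_0})^\beta\quad(R\ge1),\qquad|u(t_0)-\ell|\lesssim t_0^{-\beta/2}w\quad\text{on }\Omega_3(y_0).
\end{equation}
In particular $\Delta(t_0)\lesssim(1+t_0)^{-\beta/2}$.
\end{prop}

\begin{proof}
We argue by compactness as in \cite{AL}, in the blow-up form of Simon \cite{Si}.

\step{Step 1: Freezing the constant.} Suppose that $e(R)\le A(R/R_0)^\beta$ for all $R\ge R_0\ge1$, and that $A(\sqrt{t_0}/R_0)^\beta\ge1$. We claim that the minimizer $\ell$ at radius $R_0$ satisfies
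\begin{equation}\label{freeze}
e(R,\ell)\lesssim A(R/R_0)^\beta\qquad(R\ge R_0).
\end{equation}
For $R\ge\sqrt{t_0}$ this is clear, since the right-hand side is at least one. For $R\le\sqrt{t_0}$ the cylinder $\mathcal C_R$ has measure comparable to $R^{d+2}$. The minimizers at $R$ and at $R'\in[R,2R]$ then differ by $O(e(R)+e(R'))$. Summing a geometric series gives \eqref{freeze}.

\step{Step 2: Blow-up.} We show that there are $R_0$ and $C$ such that $e(R)\le C(R/\sqrt{t_0})^\beta$ for $R\ge R_0$. Suppose not. After translations in $\Z^d$, there are solutions $u_n$ admissible on $[0,t_n]$, with $y_0=0$ and
\[
\sup_{R\ge n}\,(\sqrt{t_n}/R)^\beta\,e_n(R)\ge2n .
\]
Choose $R_n\ge n$ realizing at least half of the supremum. Let $A_n=e_n(R_n)$, let $\ell_n$ be the minimizer, and put $\eps_n=1/R_n$. Since $A_n$ is bounded, $R_n/\sqrt{t_n}\to0$. Step 1 gives
\begin{equation}\label{growth}
e_n(NR_n,\ell_n)\lesssim A_nN^\beta\qquad(N\ge1).
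\end{equation}

Fix $N$. Apply Proposition \ref{pr:L2}(i) with $R=NR_n$ and $t_2=t_n$, and average over $t_1\in(t_n-2R^2,t_n-R^2)$. Using \eqref{growth} on dyadic annuli and the exponential decay of $\omega_R$, we find
\[
\int_{t_n-R^2}^{t_n}\int_{|y|<R}\big(\overline{|f_n|_\nu^2}+|\nabla r_n|^2\big)\lesssim R^dA_n^2N^{2\beta}.
\]
Together with \eqref{rbound} and \eqref{growth}, this verifies the hypotheses of Lemma \ref{le:compact} on $\mathcal S=(-\infty,0)$. The limit satisfies
\[
N^{-d-2}\int_{-N^2}^0\int_{|z|<N}U^2\lesssim N^{2\beta}\qquad(N\ge1).
\]

If $A=0$, then $U$ solves a heat equation with constant coefficients. Interior estimates give $|\nabla U|\lesssim N^{\beta-1}$ at any fixed point for all large $N$, so $U$ is constant.

If $A>0$, then $U$ is a bounded ancient solution of a uniformly parabolic equation in divergence form with measurable coefficients. By Nash's theorem \cite{Na}, its oscillation on a fixed cylinder is $O(N^{-\beta_0})$ for some $\beta_0>0$ and all large $N$. So $U$ is again constant.

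Let $\ell_n'\in I$ be the mean of $r_n$ over $(t_n-R_n^2,t_n)\times\{|y|<R_n\}$. The strong convergence of $U_n$ to a constant and the bound on $g_n$ give $e_n(R_n,\ell_n')=o(A_n)$. This contradicts $A_n=e_n(R_n)$.

By Step 1, the first estimate in \eqref{holder} now holds for $R\ge R_0$. It extends to $1\le R\le R_0$ by inclusion of the cylinders.

\step{Step 3: The pointwise bound.} Since $\Gamma(\ell,\ell)=0$,
\[
\Gamma(u,u)=\Gamma(u+\ell,u-\ell)=\tfrac{r+\ell}2\,L(u-\ell)+\Gamma(f,u-\ell).
\]
Hence $h=e^{\delta(t-t_0)}\omega_{1/\delta}\,(u-\ell)$ satisfies the equation of Proposition \ref{pr:Linf}, with
\[
\varrho=\tfrac{r+\ell}2,\qquad\|g\|\lesssim(\delta+\delta_0)\|h\| .
\]
We fix $\delta$ and $\delta_0$ small enough to absorb $g$. This choice does not involve $\beta$.

We have $\|h(0)\|\lesssim e^{-\delta t_0}$. For $t\le t_0$, the cylinder $\mathcal C_1(t,y)$ lies in $\mathcal C_R(t_0,y_0)$ with $R=1+|y-y_0|+\sqrt{t_0-t}$. The $L^2$ norm of $h$ on it is therefore at most
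\[
Ce^{-\delta(t_0-t)-\delta|y-y_0|}R^{1+d/2+\beta}\,t_0^{-\beta/2}\lesssim t_0^{-\beta/2}.
\]
Thus $\|h(t_0)\|\lesssim t_0^{-\beta/2}$, which is the second estimate in \eqref{holder}. Every $y$ is within distance one of $\Z^d$, so \eqref{rbound} gives the bound on $\Delta(t_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:global}}

We may assume $\delta_0\le\eta_1$. For small $\eta_0$, Proposition \ref{pr:loc} gives a nonnegative solution admissible on $[0,T_*]$. Suppose that we have one on $[0,T]$.

Proposition \ref{pr:loc} can be restarted at any time $t\le T$, with $\rho_0=r(t)$ and $\eta=\Delta(t)$. Doing so at the multiples of $T_*$ gives $\Delta(t)\le C\eta_0e^{Ct}$. With Proposition \ref{pr:holder} for $\beta=1/2$, we find that on $[2^k-1,2^{k+1}-1]\cap[0,T]$, for $k\ge0$,
\[
\Delta\le\Delta_k:=C\min\big(\eta_0e^{C2^k},\,2^{-k/4}\big).
\]
The constants do not depend on $T$. By dominated convergence,
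\[
\varpi(\eta_0):=\sum_{k\ge0}(k+1)\Delta_k\longrightarrow0\quad\text{as }\eta_0\to0 .
\]
Apply Proposition \ref{pr:L2}(ii) on these intervals successively. This yields
\[
\rho_--C\varpi(\eta_0)\le r(T,y)\le\rho_++C\varpi(\eta_0),\qquad\Delta(T)\le\varpi(\eta_0).
\]
For $\eta_0$ small, independently of $T$, Proposition \ref{pr:loc} extends $u$ to a solution admissible on $[0,T+T_*]$.

By induction the solution is global and admissible. Uniqueness follows from Proposition \ref{pr:loc}, and the decay estimate from Proposition \ref{pr:holder}. \qed

\subsection{Proof of Theorem \ref{th:limit}}

\step{Step 1: Uniqueness for the limit equation.} We recall the standard $L^1$ argument. Let $\rho$ and $\tilde\rho$ be weak solutions with the same datum. Their time derivatives lie locally in $L^2_sH^{-1}_z$. We may thus test the difference of the equations against $\phi\,\mathcal T((\rho-\tilde\rho)/\gamma)$, where $\mathcal T(a)=\max(-1,\min(1,a))$ and $\phi\ge0$ has compact support.

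Since $D$ is positive and locally Lipschitz, the term containing $\mathcal T'$ is bounded above by
\[
C\iint\phi\,\mathbf 1_{0<|\rho-\tilde\rho|<\gamma}\,|\nabla(\rho-\tilde\rho)|\,|\nabla\tilde\rho| ,
\]
which tends to zero with $\gamma$. Therefore
\[
\theta\,\partial_s|\rho-\tilde\rho|\le\sum_{j,k}\partial_j\partial_k\int_{\min(\rho,\tilde\rho)}^{\max(\rho,\tilde\rho)}D_{jk}(a)\,da ,
\]
with zero initial value. Testing against $\omega_1$ and using Gronwall's lemma gives $\rho=\tilde\rho$.

\step{Step 2: Convergence.} Proposition \ref{pr:L2}(i), with $\ell=\rho_-$, $R=N/\eps$, $t_1=0$ and $t_2=R^2$, gives
\[
\int_0^{R^2}\!\!\int_{|y|<R}\big(\overline{|f^\eps|_\nu^2}+|\nabla r^\eps|^2\big)\lesssim R^d .
\]
So Lemma \ref{le:compact} applies on $(0,\infty)$, with $A_n=1$, $\ell_n=\rho_-$ and $t_n=0$. By assumption $r^\eps(0,z/\eps)\rightharpoonup\rho_{in}$. Passing to the limit in the weak form of \eqref{massn}, we see that every limit point of $r^\eps(s/\eps^2,z/\eps)$ is a weak solution with datum $\rho_{in}$. By Step 1 the whole family converges, and so do the fluxes.

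\step{Step 3: Local uniformity.} Let $(s,z)$ range over a compact subset of $(0,\infty)\times\R^d$, and let $\gamma>0$ be small. Use \eqref{holder} and \eqref{rbound} with $t_0=s/\eps^2$, with $y_0$ a lattice point nearest to $z/\eps$, and with $R=\gamma/\eps+3$. They show that $r^\eps(s/\eps^2,z/\eps)$ differs by $O((\gamma+\eps)^\beta)$ from its mean over the macroscopic cylinder $(s-\gamma^2,s)\times B(z,\gamma)$.

For fixed $\gamma$ these means converge uniformly to those of $\rho$, which is continuous for $s>0$ by Nash's theorem. Hence $r^\eps\to\rho$ locally uniformly. Finally $\|f^\eps(s/\eps^2)\|\lesssim\eps^\beta s^{-\beta/2}$ by Theorem \ref{th:global}. \qed

\section{Qualitative study of the diffusion matrix: Darcy's law}\label{sec:darcy}

It remains to prove Theorem \ref{th:darcy}. The first assertion is a Stokes limit for the cell problem, which we obtain by the moment method of \cite{BGL}.

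\step{Step 1: Uniform bounds.} Fix $\xi\in\R^d$. For $\rho\ge1$ let $h_\rho=-\rho^{-1}\sum\xi_k\chi_k(\rho)$. Then
\begin{equation}\label{hrho}
v\cdot\nabla_xh_\rho=\rho Lh_\rho+\rho^{-1}\xi\cdot v_\parallel,\qquad\rho^{-1}D(\rho)\xi=\int_Y\av{v_\parallel h_\rho}.
\end{equation}
In this section constants do not depend on $\rho$. Let $X^2=\int_Y|h_\rho|_2^2$. The energy identity gives
\[
\rho^2\int_Y|h_\rho^\perp|_\nu^2+\rho\int_{\partial Y}\B(h_\rho)\lesssim X .
\]
Since $h_\rho$ has zero mass, Lemma \ref{le:poinc} gives $X^2\lesssim X+1$. So $X$ is bounded. Along a subsequence, weakly in $L^2(Y\times\R^3;\nu\mu)$,
\[
h_\rho\rightharpoonup h_\infty=a+b\cdot v+c|v|^2,\qquad\rho h_\rho^\perp\rightharpoonup h_1,\qquad v\cdot\nabla_xh_\infty=Lh_1 .
\]
The last equation shows that $\nabla a$, $\nabla^sb$ and $\nabla c$ are in $L^2$. By Korn's inequality, $a,b,c\in H^1(Y)$. Averaging the same equation in $v$ gives $\dv b=0$.

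\step{Step 2: The no-slip condition.} Take $\Sigma$ and $V$ as in \eqref{trace}. Both $h_\rho$ and $v\cdot\nabla_xh_\rho$ are bounded in $L^2(Y\times V)$, so the traces converge weakly on $\Sigma\times V$. Since $\int_{\partial Y}\B(h_\rho)\to0$, the trace of $h_\infty$ does not depend on $v\in V$. Thus $b=0$ on $\Sigma$, and hence on all of $\partial Y$.

\step{Step 3: The Stokes equation.} Let $\mathsf A=v\otimes v-\frac13|v|^2\mathrm{Id}$, whose entries are orthogonal to the kernel of $L$. Let $\phi\in C_c^\infty(Y;\R^3)$ be divergence free. Testing \eqref{hrho} against $\rho\,\phi\cdot v\,\mu$ and passing to the limit gives
\[
-\int_Y\nabla\phi:\av{\mathsf Ah_1}=\int_Y\xi\cdot\phi_\parallel .
\]
By the self-adjointness and isotropy of $L$, and since $\dv b=0$,
\[
\av{\mathsf Ah_1}=\av{(L^{-1}\mathsf A)\,v\cdot\nabla_xh_\infty}=-2\mathfrak m\nabla^sb .
\]
Hence $\mathfrak m\int_Y\nabla\phi:\nabla b=\int_Y\xi\cdot\phi_\parallel$, that is, $b=W_\xi/\mathfrak m$. This limit does not depend on the subsequence. By \eqref{hrho},
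\[
\rho^{-1}D(\rho)\xi\longrightarrow\int_Yb_\parallel=\mathsf K\xi/\mathfrak m .
\]

\step{Step 4: The porous medium equation.} We have $\xi\cdot\mathsf K\xi=\int_Y|\nabla W_\xi|^2$. If this vanishes, then $(\xi,0)$ is the gradient of a periodic function on the connected set $\Omega$, so $\xi=0$. Thus $\mathsf K$ is positive definite.

The solution $\rho_\lambda$ exists by Theorem \ref{th:limit} and Remark \ref{rk}(1), applied with $\lambda\rho_\pm$. The function $\lambda^{-1}\rho_\lambda(s/\lambda,z)$ takes its values in $I$, and solves \eqref{FE} with $D$ replaced by $\lambda^{-1}D(\lambda\,\cdot)$. These matrices converge uniformly on $I$ to $\rho\,\mathsf K/\mathfrak m$, so they are uniformly elliptic for large $\lambda$.

The local energy estimate and the Aubin--Lions lemma give compactness in $L^2_{loc}$. Every limit point is a weak solution of the porous medium equation with datum $\rho_{in}$. Such a solution is unique, by Step 1 of the proof of Theorem \ref{th:limit}. This completes the proof of Theorem \ref{th:darcy}. \qed

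\end{document}
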